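\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hH}{\widehat H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]

\title{Asymptotics of the spectral gaps of the non-critical almost Mathieu operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the almost Mathieu operator with a Diophantine frequency $h$ and any fixed coupling constant $0<\lambda<1$, we obtain an asymptotic formula for the length of the $k$-th spectral gap as $k\to\infty$. The length is $2\lambda^k\prod_{j<k}(2\sin\pi jh)^{-2}$ times a norming constant. This constant lies between two powers of $k$, and it is of order one for most $k$. For badly approximable $h$, a typical gap has length $\lambda^kk^{-1+o(1)}$. For every irrational $h$ and small $\lambda$, we also find the leading term for a series of gaps whose number can be a power of $1/\lambda$.
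\end{abstract}
\maketitle

\section{Introduction}

This paper is about the lengths of the gaps in the spectrum of the almost Mathieu operator
\begin{equation*}
(H_\theta y)_n=y_{n+1}+y_{n-1}+2\lambda\cos(2\pi(\theta+nh))\,y_n,\qquad y\in\ell^2(\Z).
\end{equation*}
Here $\lambda>0$, and $h\in(0,1)$ is irrational. The spectrum $\Sigma$ and the integrated density of states $N$ do not depend on $\theta$. For $k\ge1$, let $g_k=(E_k^-,E_k^+)$ be the interior of the set where $1-N$ equals the fractional part $\{kh\}$. By the gap labelling theorem and the symmetry $\Sigma=-\Sigma$, each gap is one of the intervals $\pm g_k$. Replacing $\lambda$ by $1/\lambda$ only rescales the gaps, so in the non-critical case one can assume that $\lambda<1$.

All the gaps are known to be open. For $\lambda\ne1$ this was proved in \cite{P,AJ,AYZ} in increasing generality; for $\lambda=1$ see \cite{BF}. Less is known about their lengths. Put
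\begin{equation*}
S_n=\prod_{j=1}^n|2\sin\pi jh|,\qquad S_0=1 .
\end{equation*}
Fedotov \cite{F} used the monodromization method to show that $|g_k|\ge\lambda^kS_{k-1}^{-2}(1+o(1))$ for $k\le1/(2h)$ when $\lambda$ is exponentially small in $1/h$. For Diophantine $h$ and all $\lambda<1$, Leguil, You, Zhao and Zhou \cite{LYZZ} proved exponential upper and lower bounds. Ge, You and Zhou \cite{GYZ} then found the exact rate:
\begin{equation}\label{rate}
|g_k|=\lambda^ke^{o(k)},\qquad k\to\infty .
\end{equation}
To our knowledge, this is the most precise earlier result at fixed $\lambda$.

We determine the factor $e^{o(k)}$ in \eqref{rate}. The result is an analog of the Harrell--Avron--Simon formula for the Mathieu equation \cite{Ha,AS}, with $S_{k-1}$ in the role of $(k-1)!$. We also replace the lower bound of \cite{F} by an asymptotic equality, under a power-like smallness condition. We do not treat $\lambda=1$, and we treat non-Diophantine frequencies only for small $\lambda$.

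Our main tool is a Jost function for the Aubry dual equation. It has a dense set of poles with exponentially small residues. Several ingredients come from earlier work. Normalizing solutions at $i\infty$, and factoring out a trigonometric analog of the Gamma function, are ideas of \cite{BuF,F}. We recover residues by a variant of the Lagrange interpolation argument of \cite{J}. The description of gap edges by dual eigenfunctions is that of \cite{P}, and the comparison of even and odd solutions is classical for the Mathieu equation \cite{AS}.

Below, $C$ and $c$ are positive constants depending only on $\lambda$ and $h$, and $A$ denotes positive absolute constants. Their values can change from line to line. For $t\in\R$, $\|t\|$ is the distance to $\Z$; for sequences, $\|\cdot\|$ is the $\ell^2$ norm. We write
\begin{equation*}
e(x)=e^{2\pi ix},\quad s(x)=2\sin\pi x,\quad v(x)=2\cos2\pi x,\quad x_n=x+nh,\quad p_k=\{kh\}/2 .
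\end{equation*}

\section{Main results}

Except in Theorem \ref{th:small} and its proof, we assume that $0<\lambda<1$ and that $\|nh\|\ge\gamma|n|^{-\tau}$ for some $\gamma,\tau>0$ and all $n\ne0$.

\subsection{Jost function}

\subsubsection{}
For $x\in\C$, the dual operator is
\begin{equation*}
(\hH_xy)_n=\lambda(y_{n+1}+y_{n-1})+v(x_n)\,y_n .
\end{equation*}
We call $x$ the phase. Put $L(E)=\int\ln|E-t|\,dN(t)$ and, for $\im E>0$,
\begin{equation*}
p=p(E)=\frac1{2\pi i}\int\ln(E-t)\,dN(t),\qquad \im p=-\frac{L(E)}{2\pi}<0 .
\end{equation*}
We use the following known facts.
\begin{itemize}
\item[(F1)] For real $x$ and any irrational $h$, the operator $\hH_x$ has spectrum $\Sigma$ and integrated density of states $N$ (Aubry duality, see \cite[Section 2]{AJ}).
\item[(F2)] $L=0$ on $\Sigma$ \cite{BJ}, and $N$ is $\frac12$-H\"older \cite[Theorem 1.2]{AJ}. Hence $L$ is continuous, $p$ is $\frac12$-H\"older on bounded subsets of $\{\im E\ge0\}$, and $p=(1-N)/2$ on $\Sigma$. In particular, $p(E_k^\pm)=p_k$.
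\item[(F3)] $0<|g_k|\le C\lambda^{k/2}$ \cite[Theorem 1.1]{LYZZ}.
\item[(F4)] Let $\im E>0$, and let $H'_x$ be the restriction of $H_x$ or $\hH_x$ to a half-line with endpoint $0$. If $\mu(x)=1/(E-H'_x)^{-1}(0,0)$, then $\int_0^1\ln\mu(x)\,dx=2\pi ip(E)$. This is the complex form of the Thouless formula, see \cite{CL}.
\item[(F5)] For each $\delta>0$, the $n$-step transfer matrices of the equation $\hH_xy=Ey$ are $O(e^{\delta n}\lambda^{-n})$, uniformly in $x\in\R$ and in $E$ from a complex neighborhood of $\Sigma$. This follows from (F1), (F2) and unique ergodicity, see \cite[Remark 2.1]{AJ}.
\end{itemize}
For two sequences we put $[y,y']_n=\lambda(y_{n-1}y'_n-y_ny'_{n-1})$. If $\hH_xy=Ey$ and $\hH_{x'}y'=E'y'$, then
\begin{equation}\label{green}
[y,y']_n-[y,y']_{n+1}=\big(E-E'-v(x_n)+v(x'_n)\big)\,y_ny'_n .
\end{equation}
When the Wronskian $[y,y']_n$ is constant, we omit the index.

\subsubsection{}
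Let $\im E>0$ and $d(x)=v(p)-v(x)=s(x-p)s(x+p)$. Define $\Pi_n(x)$, $n\in\Z$, by $\Pi_0=1$ and $\Pi_n(x)=d(x_n)\Pi_{n-1}(x)$. We look for solutions to $\hH_xy=Ey$ in the form
\begin{equation}\label{R}
R_n(x)=R_n(E,x)=\lambda^nf(x_{n+1})/\Pi_n(x).
\end{equation}
A direct computation gives
\begin{gather}
\big((\hH_x-E)R(x)\big)_n=\lambda^n(\cL f)(x_n)/\Pi_n(x),\label{HR}\\
(\cL f)(x)=d(x)f(x)-(E-v(x))f(x+h)+\lambda^2\frac{f(x+2h)}{d(x+h)}.\nonumber
\end{gather}
If $\cL f=0$ and \eqref{R} makes sense for $n\ge0$, then $R(x)$ denotes the solution on $\Z$ with these values. Let $K(x)=2\pi i\,e(x)/(e(x)-1)$.

\begin{theorem}\label{th:jost}
For $\im E>0$, the equation $\cL f=0$ has a unique solution of the form
\begin{equation}\label{borel}
f(x)=1+\sum_{j\ge0}\sum_\pm r_j^\pm K(x\mp p+jh),\qquad \limsup_{j\to\infty}|r_j^\pm|^{1/j}\le\lambda .
\end{equation}
The number $W=f(-i\infty)$ is not zero. The sequences $U^\pm=R(\pm p)$ are nonzero and belong to $\ell^2(\Z)$. For real $x$,
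\begin{equation}\label{wr}
[R(x),\check R(x)]=Wd(x),\qquad\text{where}\quad \check R_n(x)=R_{-n}(-x).
\end{equation}
\end{theorem}

We call $f$ the Jost function, and we define the \emph{norming constant} by
\begin{equation*}
\nu(E)=|W|\,/\,\|U^-\|^2 .
\end{equation*}
Near $\Sigma$, the function $f$ is given by the geometrically convergent series \eqref{fact}, whose coefficients are found from the explicit recursion \eqref{rec}.

\subsubsection{}
Let $\eps,\eta_0>0$ and $0<\kappa\le1$. Put $\Omega=\Sigma+i(0,\eta_0]$. A pair $(E,x)$ with $E\in\Omega$ and $|\im x|\le\eps$ is \emph{$\kappa$-regular} if
\begin{equation*}
|s(x_j\pm p)|\ge\kappa e^{-\eps j}\quad\text{for both signs and all } j\ge1 .
\end{equation*}
An energy $E\in\Omega$ is \emph{$\kappa$-nonresonant} if $|s(2p+nh)|\ge\kappa e^{-\eps|n|}$ for all $n\in\Z$. In this case the pairs $(E,\pm p)$ are $c\kappa$-regular.

\begin{theorem}\label{th:unif}
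One can choose $\eps<\ln(1/\lambda)$ and $\eta_0$ so that the following holds. If $(E,x)$ and $(E',x')$ are $\kappa$-regular, then
\begin{gather}
|R_n(E,x)|\le C\kappa^{-C}\lambda^{n/2},\qquad n\ge0,\label{R:dec}\\
|R_n(E,x)-R_n(E',x')|\le C^{1+|n|}\kappa^{-C}(|E-E'|+|x-x'|)^{1/4},\qquad n\in\Z.\label{R:hol}
\end{gather}
If $E$ and $E'$ are $\kappa$-nonresonant, then
\begin{gather}
|U_n^\pm|\le C\kappa^{-C}e^{-c|n|}\quad(n\in\Z),\qquad |U_0^\pm|+|U_1^\pm|\ge c\kappa^C,\label{U}\\
c\kappa^C\le\nu(E)\le C\kappa^{-C},\qquad |\ln\nu(E)-\ln\nu(E')|\le C\kappa^{-C}|E-E'|^c.\label{nu}
\end{gather}
\end{theorem}

\subsection{Spectral gaps}
We measure the resonances of a gap, and of an energy $E\in\Sigma$, by
\begin{equation*}
\kappa_k=\inf_{n\ne k}\|(k-n)h\|\,e^{\sqrt{|n|}},\qquad
\kappa(E)=\inf_{n\in\Z}\|N(E)+nh\|\,e^{\sqrt{|n|}} .
\end{equation*}
One has $ck^{-\tau}\le\kappa_k\le1/2$, and $\kappa(E)>0$ for $dN$-almost every $E$. Our main result is

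\begin{theorem}\label{th:main}
Let $0<\lambda<1$, let $h$ be Diophantine, and let $z_k=E_k^-+ie^{-\eps k/2}$ with $\eps$ from Theorem \ref{th:unif}. Then, for all $k\ge1$,
\begin{equation}\label{main}
|g_k|=\frac{2\lambda^k}{S_{k-1}^2}\;\nu_k,\qquad \nu_k=\nu(z_k)\big(1+O(e^{-ck})\big),
\end{equation}
and
\begin{equation}\label{main:2}
c\,\kappa_k^{C}\le\nu_k\le C\kappa_k^{-C}.
\end{equation}
If $E\in\Sigma$ and $\kappa(E)>0$, then the limit $\nu(E)=\nu(E+i0)\in(0,\infty)$ exists, and
\begin{equation}\label{main:3}
|\ln\nu_k-\ln\nu(E)|\le C\min\{\kappa_k,\kappa(E)\}^{-C}\big(|E_k^--E|+e^{-k}\big)^c .
\end{equation}
\end{theorem}

\begin{Rem}
For $dN$-almost every $E$, one has $\|N(E)+nh\|\ge c_E(1+|n|)^{-2}$ for all $n$. For such $E$ and small $\delta>0$, infinitely many $k$ satisfy $\|N(E)+kh\|\le k^{-\delta}$. Along these $k$, the numbers $\kappa_k$ are bounded away from zero: use the triangle inequality for $|n|\le k^{\delta/3}$ and the Diophantine condition for the other $n$. Moreover $E_k^-\to E$. Hence $|g_k|\sim2\nu(E)\lambda^kS_{k-1}^{-2}$ along this sequence.
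\end{Rem}

\begin{Cor}\label{cor}
One has $k^{-C}\le\nu_k\le k^C$ for $k\ge2$. For $B>1$, the set of $k$ with $\nu_k\notin[1/B,B]$ has upper density at most $CB^{-c}$. If $h$ is badly approximable, then $k^{-C}\lambda^k\le|g_k|\le k^C\lambda^k$ for $k\ge2$, and
\begin{equation*}
|g_k|=\lambda^kk^{-1+o(1)}\quad\text{as $k\to\infty$ along a set of density one.}
\end{equation*}
\end{Cor}

Besides the theorem \eqref{rate}, the introduction of \cite{GYZ} displays the bound $|g_k|\ge c\lambda^k$. Corollary \ref{cor} shows that this bound holds only up to a subexponential factor. We do not use it.

\subsection{Small coupling constant}
The next result holds for every irrational frequency.

\begin{theorem}\label{th:small}
Let $h$ be irrational, $k\ge1$, and $\delta=\min_{1\le j\le2k}\|jh\|$. There is an absolute constant $A_0$ such that, if $\lambda\le\delta^8/A_0$, then
\begin{equation*}
|g_k|=\frac{2\lambda^k}{S_{k-1}^2}\big(1+O(\lambda\delta^{-8})\big),\qquad
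\frac{E_k^-+E_k^+}2=2\cos2\pi p_k+O(\lambda^2\delta^{-8}).
\end{equation*}
The constants in the error terms are absolute.
\end{theorem}

In \cite{F} one has $h<1/2$ and $k\le[1/(2h)]$. Then $\delta=h$, except for the last $k$ when $[1/h]$ is even, in which case $\delta=h\{1/h\}$. In both cases the hypothesis of \cite{F} reads $\lambda\le e^{-c/\delta}$ with a large $c$. So Theorem \ref{th:small} contains the gap estimates of \cite{F}, and the number of gaps covered can be of order $\lambda^{-1/8}$ instead of $\ln(1/\lambda)$. The leading term is twice the lower bound stated in the arXiv version of \cite{F}; for instance, $|g_1|\sim2\lambda$.

\subsection{The plan of the paper}
In Section \ref{s:gaps} we deduce Theorem \ref{th:main} and Corollary \ref{cor} from Theorems \ref{th:jost} and \ref{th:unif}, and we prove Theorem \ref{th:small}. Theorem \ref{th:jost} is proved in Section \ref{s:jost}, and Theorem \ref{th:unif} in Section \ref{s:unif}. Section \ref{s:sin} contains the estimates for products of sines used throughout.

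\section{The Jost function and the spectral results}\label{s:gaps}

In Sections \ref{ss:edge} and \ref{ss:main}, $k$ is large and $\eta=e^{-\eps k/2}$. By (F3), $|g_k|\le\eta$. Since $|g_k|>0$, finitely many values of $k$ can be absorbed in the constants.

\subsection{Eigenfunctions at the gap edges}\label{ss:edge}

Let $E\in\Sigma$, $0<t\le\eta_0$, $b\in\R$ and $j\in\{1,2\}$. Then
\begin{equation}\label{sq}
|s(jp(E+it)+b)|\ge c\max\{t,\ \|jp(E)+b\|^2\}.
\end{equation}
Indeed, the left-hand side is at least $ct$, because $L(E+it)\ge ct$ by Lemma \ref{le:u} below. It is also at least $4\|jp(E)+b\|-Ct^{1/2}$ by (F2).

As $2p_k\equiv kh \pmod 1$, estimate \eqref{sq} has the following consequences.
\begin{itemize}
\item[(a)] The energies $E_k^\pm+i\eta$ are $c\kappa_k^2$-nonresonant. For $n=-k$, use the bound $c\eta$.
\item[(b)] For $E=E_k^\pm+it$ with $0<t\le\eta$, the pairs $(E,p(E))$ and $(E,2p_k-p(E))$ are $k^{-C}$-regular.
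\item[(c)] For $0\le n\le k/2+1$, the pair $(z_k,-p_k+nh)$ is $k^{-C}$-regular. The only exponentially small factor occurs for $j=k-n$, and it is at least $c\eta\ge ce^{-\eps j}$.
\end{itemize}

\begin{lemma}\label{le:edge}
Each endpoint $E_*$ of $g_k$ is an eigenvalue of $\hH_{-p_k}$. It has a real eigenfunction $y$ such that $y_{k-n}=\pm y_n$ and
\begin{equation}\label{tail}
|y_{k+j}|\le k^C\lambda^{j/2}(|y_k|+|y_{k+1}|),\qquad j\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $E=E_*+it$ and $t\to0$. By (b) and \eqref{R:hol}, the sequences $U^+=R(E,p)$ and $R(E,2p_k-p)$ tend pointwise to the same solution $V$ to $\hH_{p_k}V=E_*V$. By \eqref{R:dec}, $|V_j|\le k^C\lambda^{j/2}$ for $j\ge0$. Comparing $V$ with $U^+(E_*+i\eta)$ by means of (a), \eqref{R:hol} and \eqref{U}, we get $|V_0|+|V_1|\ge k^{-C}$.

The sequences $R_n(E,2p_k-p)$ and $U^+_{-k-n}$ solve the same equation and decay as $n\to+\infty$. So their Wronskian is zero. In the limit, $V_{-k-n}$ is proportional to $V_n$, and hence $V_{-k-n}=\pm V_n$. A decaying solution to a real equation is real up to a constant factor. We take for $y_n$ a real multiple of $V_{n-k}$.
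\end{proof}

\subsection{The lengths of the gaps: proof of Theorem \ref{th:main}}\label{ss:main}

Put $x=-p_k$, $z=z_k$, $R=R(z,x)$ and $\widetilde R_n=R_{k-n}$. The quantities $p$, $d$, $W$ and $U^-$ are taken at the energy $z$. Both $R$ and $\widetilde R$ solve $\hH_xy=zy$.

\subsubsection{The Wronskian}
Since $x_k\equiv-x\pmod1$, formula \eqref{R} gives $\widetilde R=\lambda^k\check R(x)/\Pi_k(x)$ and $d(x_k)=d(x)$. So \eqref{wr} implies that $[R,\widetilde R]=W\lambda^k/\Pi_{k-1}(x)$. As $p=p_k+O(\eta^{1/2})$, we have
\begin{equation*}
|d(x_j)|=|s(jh)\,s((k-j)h)|\,\big(1+O(k^\tau\eta^{1/2})\big),\qquad 0<j<k .
\end{equation*}
Therefore
\begin{equation}\label{wr:k}
|[R,\widetilde R]|=|W|\,\lambda^kS_{k-1}^{-2}\,\big(1+O(e^{-ck})\big).
\end{equation}

\subsubsection{Even and odd solutions}
Let $m=[k/2]$. Let $\varphi^\pm(E)$ be the solutions to $\hH_x\varphi=E\varphi$ with $\varphi^\pm_{k-n}=\pm\varphi^\pm_n$. We normalize them by $\varphi^\pm_{m+1}=1$, except that for even $k$ we require $\varphi^+_m=1$. Then $[\varphi^+(E),\varphi^-(E')]_{m+1}$ does not depend on $E$ and $E'$. It equals $2\lambda$ for odd $k$ and $\lambda$ for even $k$.

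One has $\varphi^\pm(z)=b_\pm(\widetilde R\pm R)$ with some constants $b_\pm$. By (c) and \eqref{R:dec}, $|f(x_{n+1})|=|R_0(z,x_n)|\le k^C$ for $0\le n\le k/2+1$. For these $n$, Lemma \ref{le:sin} gives $|\Pi_n(x)|\ge e^{-o(k)}$, and so $|R_n|\le\lambda^ne^{o(k)}$. The normalization of $\varphi^\pm$ now implies that
\begin{equation}\label{b}
|b_\pm|\ge\lambda^{-k/2}e^{-o(k)} .
\end{equation}

\begin{lemma}\label{le:appr}
Let $y=\varphi^\sigma(E_*)$, $\sigma\in\{+,-\}$, be an eigenfunction from Lemma \ref{le:edge}. Then
\begin{equation*}
\sum_{n>m}|y_n/b_\sigma-U^-_{k-n}|^2\le e^{-ck}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $M=[c_1k]$ with a small $c_1>0$, and let $m<n\le k+M$. We have $|E_*-z|\le2\eta$. Telescoping the difference of the two products of transfer matrices and using (F5), we get $|y_n-\varphi^\sigma_n(z)|\le\eta\lambda^{m-n}e^{o(k)}$. By \eqref{R:dec}, $|R_n|\le k^C\lambda^{k/4}$. Together with \eqref{b}, this yields
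\begin{equation*}
y_n/b_\sigma=R_{k-n}+O\big(\eta\lambda^{-M}e^{o(k)}+k^C\lambda^{k/4}\big).
\end{equation*}
For $|j|\le M$, estimate \eqref{R:hol} gives $|R_j-U_j^-|\le C^Mk^C\eta^{1/8}$. For $j>M$, both $R_j$ and $U^-_j$ are $O(k^Ce^{-cM})$. If $c_1$ is small, all these errors are exponentially small in $k$. Finally, for $n>k+M$, both $y_n/b_\sigma$ and $U^-_{k-n}$ are $O(k^Ce^{-c(n-k)})$ by \eqref{tail} and \eqref{U}.
\end{proof}

\subsubsection{Completion of the proof}
Let $y=\varphi^\sigma(E_k^-)$ and $y'=\varphi^{\sigma'}(E_k^+)$ be the eigenfunctions at the two edges. They are real, and $k^{-C}\le\|U^-\|\le k^C$. So Lemma \ref{le:appr} and \eqref{U} give
\begin{equation}\label{scal}
\sum_{n>m}y_ny'_n=b_\sigma\overline{b_{\sigma'}}\,\|U^-\|^2\big(1+O(e^{-ck})\big).
\end{equation}
By \eqref{b}, this quantity is exponentially large. If $\sigma=\sigma'$, then the orthogonality of $y$ and $y'$ in $\ell^2(\Z)$ would bound it by $1/2$. Hence $\sigma\ne\sigma'$. Summing \eqref{green} over $n>m$, we obtain
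\begin{equation*}
|g_k|\,\Big|\sum_{n>m}y_ny'_n\Big|=|[y,y']_{m+1}|=|[\varphi^+(z),\varphi^-(z)]|=2|b_+b_-|\,|[R,\widetilde R]| .
\end{equation*}
Together with \eqref{wr:k} and \eqref{scal}, this proves \eqref{main}.

Estimate \eqref{main:2} follows from (a) and \eqref{nu}. If $\kappa(E)>0$, then by \eqref{sq} all the energies $E+it$, $0<t\le\eta_0$, are $c\kappa(E)^2$-nonresonant. So \eqref{nu} implies the existence of $\nu(E+i0)$ and estimate \eqref{main:3}. \qed

\subsection{Proof of Corollary \ref{cor}}
The first statement follows from \eqref{main:2} and the bound $\kappa_k\ge ck^{-\tau}$.

The integers $j$ with $\|jh\|<\delta$ include $0$, and they are $(\gamma/2\delta)^{1/\tau}$-separated. So the number of $k\le M$ with $\kappa_k<\kappa$ is at most
\begin{equation*}
C\sum_{n\in\Z}(M+|n|)\big(\kappa e^{-\sqrt{|n|}}\big)^{1/\tau}\le C\kappa^{1/\tau}M .
\end{equation*}
With \eqref{main:2}, this gives the second statement. In particular, $\nu_k=k^{o(1)}$ along a set of density one.

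For badly approximable $h$, one has $\ln S_n=O(\ln n)$ \cite{Lu}, and $\ln S_n=(\frac12+o(1))\ln n$ along a set of density one \cite{Bo}. This gives the remaining statements. \qed

\subsection{Small coupling constant: proof of Theorem \ref{th:small}}
In this subsection all constants are absolute. Put
\begin{equation*}
\sigma=\lambda\delta^{-8},\qquad \Delta=\lambda^kS_{k-1}^{-2},\qquad d(x)=v(p_k)-v(x)=s(x-p_k)s(x+p_k).
\end{equation*}
One has $\delta\le1/(2k+1)$ and $\lambda^k4^{-k}\le\Delta\le\lambda$. We assume that $x$ and $E$ are real and that $|E-v(p_k)|\le4\lambda$.

\subsubsection{Reduction to the resonant sites}
Let $\varrho=c_0\delta^2$ with a small $c_0>0$. We say that a site $n$ is resonant of type $\pm$ if $\|x_n\mp p_k\|<\varrho$. The two types exclude each other, and $n$ has type $-$ if and only if $n+k$ has type $+$. So the resonant sites split into pairs $(n,n+k)$.

Let $l>0$ be the distance between two resonant sites. Then $\|lh\|<2\varrho$ if their types agree, and $\|(l\pm k)h\|<2\varrho$ for one of the signs otherwise. Hence $l>k$ unless the sites form a pair, and $l>2k$ if their types agree.

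At the nonresonant sites, $|d(x_n)|\ge c\delta^3$. So the restriction of $E-\hH_x$ to these sites is invertible by a Neumann series. Let $\mathcal M$ be the corresponding Schur complement. It is a Jacobi matrix on the ordered set of resonant sites, and $E\in\Sigma$ if and only if $\mathcal M$ is not invertible.

\subsubsection{Off-diagonal entries}
The entry linking consecutive resonant sites $n$ and $n+l$ is $-\lambda^l/P$. Here $P$ is the determinant of the block of $E-\hH_x$ between them. By Gaussian elimination,
\begin{equation*}
P=\prod_{j=1}^{l-1}d(x_{n+j})\big(1+O(\lambda\delta^{-3})\big).
\end{equation*}
For a pair with $x_n\equiv-p_k+y$, $|y|<\varrho$, the entry is therefore $-b$, where
\begin{equation}\label{bb}
|b|=\Delta\big(1+O(|y|\delta^{-2}+\sigma)\big).
\end{equation}

Consider any other link. The product of the numbers $d(x_{n+j})$ consists of $2(l-1)$ sines, each of modulus at least $4\varrho$. Each end of the block contributes $k-1$ sines of the form $\pm s(jh+O(\varrho))$, $1\le j<k$, whose product is comparable with $S_{k-1}$. These two groups are disjoint, since either the types differ or $l>2k$. So the entry is at most $C\Delta(C\lambda\varrho^{-2})^{l-k}\le C\sigma\Delta$.

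\subsubsection{Diagonal entries}
The nonresonant blocks next to the left site $n$ of a pair have $k-1$ sites on the right and at least $k$ sites on the left. Let us shorten the left block to $k$ sites. In the Neumann series this removes only paths with at least $2k$ steps. So the diagonal entry changes by at most $\lambda(C\lambda\delta^{-3})^{2k+1}\le\sigma\Delta$. Thus it equals $D(E,y)+O(\sigma\Delta)$, where
\begin{equation*}
D(E,y)=E-v(y-p_k)-\lambda^2\Gamma(E,y).
\end{equation*}
Here $\Gamma$ is the sum of the diagonal Green functions of $\hH_{y-p_k}$ on the blocks $[-k,-1]$ and $[1,k-1]$, taken at the sites next to $0$. By reflection, the entry at $n+k$ is $D(E,-y)+O(\sigma\Delta)$.

On these two blocks $|d|\ge c\delta^2$. So the derivatives of $\Gamma$ of order $j\le2$ are $O(\delta^{-2-2j})$. Hence the equation $D(E,0)=0$ has a unique root $E_c=v(p_k)+O(\lambda^2\delta^{-2})$. Also, $\beta=\partial_yD(E,0)$ satisfies $|\beta|\ge2\delta$, because $|v'(p_k)|\ge8\pi\delta$.

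\subsubsection{The gap}
Let $E=E_c+t$ with $|t|\le\Delta$. The block of $\mathcal M$ corresponding to a pair is
\begin{equation*}
tI+\begin{pmatrix}\beta y&-b\\-b&-\beta y\end{pmatrix}+O(\sigma\Delta+y^2).
\end{equation*}
We claim that $\sqrt{\beta^2y^2+b^2}-Cy^2\ge\Delta(1-C\sigma)$. For $|y|\le\Delta/\delta$, this follows from \eqref{bb}. For $\Delta/\delta\le|y|<\varrho$, the left-hand side is at least $\delta|y|$ if $c_0$ is small. The links between different pairs form an operator of norm $O(\sigma\Delta)$. So $\mathcal M$ is invertible for $|t|\le\Delta(1-C\sigma)$.

Now take $x=-p_k$, so that $y=0$ for the pair $(0,k)$, and take $t=\pm\Delta$. One of the vectors $\delta_0\pm\delta_k$ is mapped by $\mathcal M$ to a vector of norm $O(\sigma\Delta)$. Extend it to the nonresonant sites so that the equation $\hH_xy=Ey$ holds there. This shows that $\operatorname{dist}(E_c\pm\Delta,\Sigma)=O(\sigma\Delta)$. Hence $E_c$ lies in a gap with endpoints $E_c\pm\Delta(1+O(\sigma))$.

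Finally, let $\lambda$ decrease to zero. The point $E_c$ moves continuously and stays in a gap, so $N(E_c)$ is constant. It tends to the value $1-2p_k$ of the free integrated density of states at $v(p_k)$. So this gap is $g_k$. \qed

\section{Construction of the Jost function}\label{s:jost}

In this section $\im E>0$.

\subsection{An eigenfunction with a complex phase}

\begin{lemma}\label{le:u}
There is a nonzero $u=u(E)\in\ell^1(\Z)$, analytic in $E$, such that $\hH_pu=Eu$ and $u\to\delta_0$ as $E\to i\infty$. Moreover, $2\sinh L(E)\ge\im E$.
\end{lemma}

\begin{proof}
Let $\mu$ be the function from (F4) for $H_x$ on $(-\infty,0]$. It is jointly analytic in $E$ and in $x$ near $\R$. It satisfies $\im\mu>0$ and $\mu(x)+1/\mu(x-h)=E-\lambda v(x)$. By (F4) and the Diophantine condition, the equation
\begin{equation*}
\chi(x+h)-\chi(x)=\ln\mu(x)-2\pi ip
\end{equation*}
has an analytic periodic solution with zero mean. The function $\psi=e^\chi$ satisfies
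\begin{equation*}
e(p)\psi(x+h)+e(-p)\psi(x-h)+\lambda v(x)\psi(x)=E\psi(x).
\end{equation*}
So its Fourier coefficients form the required sequence $u$. As $E\to i\infty$, one has $\mu/E\to1$ uniformly in a fixed strip, and hence $\psi\to1$ in a smaller strip. Lastly, $\im E\,\|u\|^2=\sum_n\im v(p+nh)|u_n|^2\le2\sinh L\,\|u\|^2$.
\end{proof}

\subsection{Series of simple fractions}
Let $\vartheta\notin\R$. In this subsection, $d$, $\Pi_n$, $R$ and $\cL=\cL_\vartheta$ are defined with $\vartheta$ in place of $p$. We denote by $\cB(\vartheta)$ the space of series \eqref{borel} with $\vartheta$ in place of $p$ and with an arbitrary constant term.

Let $f\in\cB(\vartheta)$. It is analytic outside the two lines $\im x=\pm\im\vartheta$. The limits $\phi_\pm=f(\pm i\infty)$ satisfy
\begin{equation}\label{phi}
\phi_--\phi_+=2\pi i\sum_{j,\pm}r_j^\pm .
\end{equation}
The series converges uniformly on almost every vertical line. On a short vertical segment centered at a point of $\pm\vartheta+h\Z$, it converges together with its derivative once the singular term, if there is one, is removed. This follows from the Diophantine condition.

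Thus the numbers $r_j^\pm$ are residues, computed along vertical segments. In particular, \emph{if $f$ vanishes above both lines, or below both lines, then $f=0$}. Indeed, the residues on the nearer line vanish, so $f$ continues analytically across it, and then the other residues vanish too.

\begin{lemma}\label{le:B}
The operator $\cL$ maps $\cB(\vartheta)$ into itself, and $\cL f$ has zero residues at $\pm\vartheta$. If $\cL f=0$, then $[R(x),\check R(x)]=\phi_+\phi_-\,d(x)$ outside the two lines.
\end{lemma}

\begin{proof}
Expand each term of $\cL f$ in simple fractions. The coefficients that appear grow at most polynomially in $j$. So $\cL f$ is the sum of an element of $\cB(\vartheta)$ and a linear combination of $e(x)$ and $e(-x)$. Since $d+v$ is constant, $\cL f$ is bounded as $\im x\to\pm\infty$, and this combination is zero. Only the term $d(x)f(x)$ could be singular at $\pm\vartheta$, and $d(\pm\vartheta)=0$.

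If $\cL f=0$, consider
\begin{equation*}
\frac{[R(x),\check R(x)]}{d(x)}=f(x)f(h-x)-\lambda^2\,\frac{f(x+h)f(2h-x)}{d(x)d(x-h)} .
\end{equation*}
One has $R_n(x+h)=R_{n+1}(x)d(x+h)/\lambda$ and $\check R_n(x+h)=\check R_{n+1}(x)\lambda/d(x)$. So this function has periods $1$ and $h$, and it is constant in each of the three regions bounded by the two lines. It is continuous on almost every vertical line, and it tends to $\phi_+\phi_-$ at $i\infty$.
\end{proof}

For $f\in\cB(\vartheta)$, let $U_n^\pm$ be the limit of \eqref{R} as $x\to\pm\vartheta$ vertically. For $n\ge0$ this is just $R_n(\pm\vartheta)$, while
\begin{equation}\label{res}
U^\pm_{-j-1}=\lambda^{-j-1}\,r_j^\pm\,d'(\pm\vartheta)\prod_{i=1}^jd(\pm\vartheta-ih),\qquad j\ge0 .
\end{equation}
By Lemma \ref{le:sin}, $|R_n(x)|\le\lambda^ne^{o(n)}$ as $n\to+\infty$. This holds uniformly for real $x$ and for $x$ on short vertical segments through $\pm\vartheta$.

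\subsection{Power series}
Let $\zeta=e(x)$ and $q=e(h)$. Put
\begin{equation*}
\Xi_\vartheta(\zeta)=\exp\Big(-\sum_{l\ge1}\frac{v(l\vartheta)\,\zeta^l}{l(1-q^l)}\Big),\qquad |\zeta|<e^{-2\pi|\im\vartheta|}.
\end{equation*}
Then $\Xi_\vartheta(\zeta)=-\zeta d(x)\,\Xi_\vartheta(q\zeta)$. Substitute $f=F/\Xi_\vartheta$, where $F=\sum_{l\ge0}F_l\zeta^l$. The equation $\cL_\vartheta f=0$ becomes
\begin{equation}\label{rec}
(q^{l+1}-1)F_{l+1}=Eq^lF_l-(q^{l-1}-\lambda^2q^{2l-1})F_{l-1},\qquad F_{-1}=0 .
\end{equation}
This recursion does not involve $\vartheta$. Below, $F(\zeta;E)$ is its solution with $F_0=1$.

A solution $f\in\cB(\vartheta)$ equals $\phi_+F/\Xi_\vartheta$ near $i\infty$. So it is determined by $\phi_+$, and $\phi_+\ne0$ unless $f=0$. The function $\overline{f(\bar x)}\in\cB(\bar\vartheta)$ solves the equation for $\bar E$. So $\phi_-\ne0$ as well.

\subsection{Proof of Theorem \ref{th:jost}}
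Let $\vartheta=p$. Given $(\phi_+,a_+,a_-)\in\C^3$, choose $r_j^\pm$ in \eqref{res} so that $U^\pm_n=a_\pm u_{\pm n}$ for all $n<0$. Since $u$ is bounded, Lemma \ref{le:sin} shows that this defines a function $f\in\cB(p)$. The map $(\phi_+,a_+,a_-)\mapsto f$ is injective.

Let $x\to\pm p$ in \eqref{HR} with $n<0$. We see that $\cL f$ has zero residues at $\pm p-jh$ for $j\ge2$. Its residue at $\pm p-h$ vanishes if and only if $U_0^\pm=a_\pm u_0$. Hence $\cL f=0$ if and only if $(\phi_+,a_+,a_-)$ is in the kernel of the linear map
\begin{equation*}
T(E):(\phi_+,a_+,a_-)\mapsto\big(U_0^+-a_+u_0,\ U_0^--a_-u_0,\ (\cL f)(i\infty)\big).
\end{equation*}
This $3\times3$ matrix is analytic in $E$.

Take a nonzero triple for which the first two components vanish. Then $\cL f$ is a constant $C_0$. By \eqref{HR}, $((\hH_p-E)U^+)_n$ equals $C_0\lambda^n/\Pi_n(p)$ for $n\ge0$ and vanishes for $n<0$. Since $U^+\in\ell^1$, we can multiply by $u_n$ and sum over $n$. This gives
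\begin{equation*}
C_0\sum_{n\ge0}u_n\lambda^n/\Pi_n(p)=0 .
\end{equation*}
One has $|\Pi_n(p)|\ge S_n(2\sinh L)^n$, and $S_n\ge e^{-o(n)}$. So the sum tends to $1$ as $E\to i\infty$. Thus $C_0=0$ and $\det T(E)=0$ for all $E$ near $i\infty$. By analyticity, $\det T\equiv0$.

So, for each $E$, there is a nonzero solution $f\in\cB(p)$. We normalize it by $\phi_+=1$. Uniqueness, the fact that $W\ne0$, and \eqref{wr} have been checked above. Moreover, $U_n^\pm=a_\pm u_{\pm n}$ for all $n$.

It remains to show that $a_\pm\ne0$. Let $x=p+it$ with $t\to0$. Since $[R(p),\check R(p)]=0$, Lemma \ref{le:B} gives
\begin{equation*}
Wd(x)=[R(x),\check R(p)]_0+[R(p),\check R(x)]_0+O(t^2).
\end{equation*}
By \eqref{green}, the two brackets on the right are
\begin{equation*}
\sum_{n\ge0}\big(v(p+nh)-v(x_n)\big)R_n(x)U^-_{-n},\qquad
\sum_{n<0}\big(v(p+nh)-v(x_n)\big)U^+_nR_{-n}(-x).
\end{equation*}
Dividing by $it$ and passing to the limit, we obtain
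\begin{equation}\label{norm}
v'(p)\,W=a_+a_-\sum_{n\in\Z}v'(p+nh)\,u_n^2 .
\end{equation}
The left-hand side is not zero. This completes the proof. \qed

\section{Uniform estimates}\label{s:unif}

We fix an $\eps>0$ that is small compared with $\min\{1,\ln(1/\lambda)\}$. The symbol $\omega_n$ stands for various expressions of the form $Ce^{A\eps n}$. The absolute constants $A$ do not depend on $\eps$, and there are finitely many of them. So we can assume that $A\eps$ is always as small a fraction of $\ln(1/\lambda)$ as we need. We choose $\eta_0<1$ so that $L\le\eps$ in the complex $4\eta_0$-neighborhood of $\Sigma$.

\subsection{Taylor coefficients}

\begin{lemma}\label{le:taylor}
If $\operatorname{dist}(E,\Sigma)\le3\eta_0$ and $|\im\vartheta|\le\eps$, then the coefficient of $\zeta^l$ in $F(\zeta;E)/\Xi_\vartheta(\zeta)$ is bounded by $\omega_l$.
\end{lemma}

\begin{proof}
By \eqref{rec}, $F_l$ is a polynomial in $E$, and $|F_l|\le(|E|+4)^l/S_l$. So the subharmonic functions $l^{-1}\ln|F_l(E)|$ are locally uniformly bounded from above.

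For $\im E>0$, the function $F=f\,\Xi_p$ is analytic in the disc $|\zeta|<e^{-L(E)}$. The same holds for $\im E<0$, as one sees by using $\overline{f(\bar x)}$. Hence $\limsup l^{-1}\ln|F_l(E)|\le L(E)$ almost everywhere. By the Hartogs lemma (the sub-mean value inequality combined with Fatou's lemma), $|F_l(E)|\le\omega_l$ uniformly for the $E$ we consider. Finally, $1/\Xi_\vartheta$ is uniformly bounded for $|\zeta|\le e^{-7\eps}$.
\end{proof}

\subsection{A factorial series}
Put
\begin{equation*}
t_j^\pm=e(jh\mp\vartheta),\qquad D_n(\zeta)=\prod_{j=0}^{n-1}(1-t_j^+\zeta)(1-t_j^-\zeta).
\end{equation*}
Let $T_n$ be the Taylor polynomial of degree $2n$ of $D_nF/\Xi_\vartheta$. Then $T_0=1$ and
\begin{equation*}
\frac{T_{n+1}}{D_{n+1}}-\frac{T_n}{D_n}=\frac{\zeta^{2n+1}(\alpha_n+\beta_n\zeta)}{D_{n+1}} .
\end{equation*}
Here $\alpha_n$ and $\beta_n+(t_n^++t_n^-)\alpha_n$ are the coefficients of $\zeta^{2n+1}$ and $\zeta^{2n+2}$ in $D_nF/\Xi_\vartheta$. They are analytic in $(E,\vartheta)$. By Lemmas \ref{le:taylor} and \ref{le:sin}, they are bounded by $\omega_n$ in the domain of Lemma \ref{le:taylor}.

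From now on, $\alpha_n$, $\beta_n$ and $D_n$ are taken at $\vartheta=p(E)$. The Cauchy estimates and (F2) give, for $E,E'\in\Omega$,
\begin{equation}\label{ab:hol}
|\alpha_n(E)-\alpha_n(E')|+|\beta_n(E)-\beta_n(E')|\le\omega_n|E-E'|^{1/2}.
\end{equation}

We use the following elementary observation. If $t=e(-b)$, then $K(x-b)=-2\pi i\sum_{l\ge1}(t\zeta)^l$ near $\zeta=0$. So, for a polynomial $Q$ of degree at most $2n$, the terms of degree greater than $2n$ in $Q(\zeta)K(x-b)$ sum to
\begin{equation}\label{rem}
(t\zeta)^{2n}\,Q(1/t)\,K(x-b).
\end{equation}
Apply this to \eqref{borel} with $Q=D_n$. Only the terms with $j\ge n$ contribute to $f-T_n/D_n$. Fix $E\in\Omega$ and a regular pair $(E,x)$. By Lemma \ref{le:sin}, this remainder is $O(\omega_n\lambda^n)$ at each of the points $x_1,x_2,\dots$ and at $-i\infty$. So is its residue at any fixed pole. Hence
\begin{equation}\label{fact}
f=1+\sum_{n\ge0}\frac{\zeta^{2n+1}(\alpha_n+\beta_n\zeta)}{D_{n+1}(\zeta)},\qquad W=1+\sum_{n\ge0}\beta_nq^{-n(n+1)},
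\end{equation}
and the residues can be computed term by term. The key point is that these series converge uniformly up to the spectrum.

\begin{Pro}\label{pro}
There is an absolute constant $A_1$ such that, with $\xi=A_1^{-1}\ln(1/\lambda)$,
\begin{equation*}
|\alpha_n|+|\beta_n|\le Ce^{-\xi n},\qquad c\le|W|\le C\qquad\text{for all } E\in\Omega .
\end{equation*}
\end{Pro}

\begin{proof}
Let $\eta=\im E$. By Lemma \ref{le:u}, $c\eta\le|\im p|\le\eps/2\pi$.

\smallskip
\textbf{1.} \emph{Recentering.} Choose $m$ so that $|u_m|=\max_n|u_n|$, and put $\vartheta=p+mh$. For any non-real $\vartheta'$,
\begin{equation}\label{shift}
\frac{\Xi_{\vartheta'}}{\Xi_{\vartheta'\pm h}}=\frac{1-e(x\pm\vartheta')}{1-e(x\mp\vartheta'-h)} .
\end{equation}
Multiplication by this function removes one pole and adds another, and it maps $\cB(\vartheta')$ into $\cB(\vartheta'\pm h)$. So $\tilde f=f\,\Xi_p/\Xi_\vartheta$ belongs to $\cB(\vartheta)$. Near $i\infty$ it equals $F/\Xi_\vartheta$. Hence $\cL_\vartheta\tilde f$ vanishes near $i\infty$, and therefore everywhere.

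In steps 1--4, the symbols $r_j^\pm$, $t_j^\pm$, $\phi_\pm$, $d$, $R$ and $U^\pm$ refer to $\tilde f$ and $\vartheta$; in particular $\phi_+=1$. The solutions $U_n^\pm$ decay as $n\to+\infty$. So they are proportional to the bounded solutions $u_{m\pm n}$. By the choice of $m$ and by the equation,
\begin{equation*}
\sup_n|U^\pm_n|=|U^\pm_0|\le C(|U^\pm_{-1}|+|U^\pm_{-2}|).
\end{equation*}
Let $r$ be the largest of the four numbers $|r_0^\pm|$, $|r_1^\pm|$. Then \eqref{res} and Lemma \ref{le:sin} give
\begin{equation}\label{r:1}
|r_j^\pm|\le\eta^{-1}\omega_j\lambda^j\,r .
\end{equation}

\smallskip
\textbf{2.} \emph{Interpolation.} For $l\ge1$, the coefficient of $\zeta^l$ in $\tilde f$ is $-2\pi i\sum_{j,\pm}r_j^\pm(t_j^\pm)^l$. It is bounded by $\omega_l$ by Lemma \ref{le:taylor}. Let $t_*$ be the node $t_j^\pm$, $j\le1$, at which the maximum $r$ is attained. For $n\ge2$, put
\begin{equation*}
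P(t)=\frac{t}{t-t_*}\prod_{j=0}^{n-1}(t-t_j^+)(t-t_j^-).
\end{equation*}
By Lemma \ref{le:sin}, the coefficients of $P$ and all its values $P(t_j^\pm)$ are bounded by $\omega_n$, and $|P(t_*)|\ge\eta/\omega_n$. The sum $\sum_{j,\pm}r_j^\pm P(t_j^\pm)$ is a linear combination of Taylor coefficients of $\tilde f$, so it is bounded by $\omega_n$. In this sum, the only nonzero term with $j<n$ is the one at $t_*$. So \eqref{r:1} yields
\begin{equation*}
\eta\,r\le\omega_n\big(1+\eta^{-1}\lambda^nr\big).
\end{equation*}
Take the least $n\ge2$ for which $\omega_n\lambda^n\le\eta^2/2$. Since $\omega_n\le C\lambda^{-n/2}$, for this $n$ we have $\omega_n\le C\eta^{-2}$. Thus $r\le C\eta^{-3}$.

The same argument applies to $\overline{\tilde f(\bar x)}/\bar\phi_-$, which equals $F(\zeta;\bar E)/\Xi_{\bar\vartheta}$ near $i\infty$. Hence
\begin{equation}\label{r:2}
|r_j^\pm|\le C\eta^{-4}\lambda^{j/2}\min\{1,|\phi_-|\}.
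\end{equation}
By \eqref{phi}, this implies that $|\phi_-|\ge c\eta^4$.

\smallskip
\textbf{3.} \emph{The center $m$ is close to zero.} Let $x$ be real. The solutions $R(x)$ and $\check R(x)$ decay at $+\infty$ and $-\infty$ respectively. So, by Lemma \ref{le:B},
\begin{equation*}
(E-\hH_x)^{-1}(0,0)=\frac{\tilde f(x+h)\,\tilde f(h-x)}{\phi_-\,d(x)} .
\end{equation*}
The imaginary part of the left-hand side has modulus at least $c\eta$. Also $|d(x)|\ge c\eta^2$, and $|\tilde f(x)|\le C\eta^{-5}$ by \eqref{r:2}. Therefore $|\tilde f|\ge c\eta^{12}$ on $\R$.

Let $\iota$ be the winding number of $\tilde f$ on $\R/\Z$. By \eqref{r:2}, it does not change if we drop from $\tilde f$ the terms with $j\ge n$, for some $n$ with $\lambda^{-n}\le C\eta^{-A}$. What remains is a rational function of $\zeta$ of degree at most $2n$. So $|\iota|\le2n$.

For $\hH_x$ on $[0,\infty)$, the function from (F4) is
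\begin{equation*}
\mu(x)=\lambda R_{-1}(x)/R_0(x)=d(x)\tilde f(x)/\tilde f(x+h).
\end{equation*}
We have $d(x)=e(\vartheta)(1-e(x-\vartheta))(1-e(-x-\vartheta))$ and $\im\vartheta<0$. So $\int_0^1\ln\mu\,dx\equiv2\pi i(\vartheta-\iota h)\pmod{2\pi i}$. By (F4), $(m-\iota)h\in\Z$. Hence $m=\iota$, and
\begin{equation}\label{m}
\lambda^{-|m|}\le C\eta^{-A}.
\end{equation}

\smallskip
\textbf{4.} \emph{An estimate depending on $\eta$.} Let $n>|m|$. By \eqref{shift}, $D_nf=Q\tilde f$, where
\begin{equation*}
Q(\zeta)=\prod_{j=0}^{n+m-1}(1-t_j^+\zeta)\prod_{j=0}^{n-m-1}(1-t_j^-\zeta).
\end{equation*}
By \eqref{rem}, only the poles of $\tilde f$ with $j\ge n-|m|$ contribute to the coefficients of $\zeta^{2n+1}$ and $\zeta^{2n+2}$ in $Q\tilde f$. So \eqref{r:2} and \eqref{m} give
\begin{equation}\label{ab}
|\alpha_n|+|\beta_n|\le\omega_n\eta^{-4}\lambda^{(n-|m|)/2}\le\omega_n\eta^{-A_2}\lambda^{n/2}
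\end{equation}
with an absolute constant $A_2\ge1$. For $n\le|m|$ the same estimate holds, since $|\alpha_n|+|\beta_n|\le\omega_n$.

\smallskip
\textbf{5.} \emph{Removing $\eta$.} Let $\eta_n=\lambda^{n/(4A_2)}$. We can assume that $n$ is so large that $\eta_n\le\eta_0$. If $\eta\ge\eta_n$, we use \eqref{ab}. Otherwise we use \eqref{ab} at the point $\re E+i\eta_n$, and then \eqref{ab:hol}. In both cases
\begin{equation*}
|\alpha_n|+|\beta_n|\le\omega_n\big(\lambda^{n/4}+\lambda^{n/(8A_2)}\big).
\end{equation*}
This proves the first statement with $A_1=10A_2$. By \eqref{fact}, $|W|\le C$.

In view of the factor $|\phi_-|$ in \eqref{r:2}, steps 4 and 5 also apply to $\overline{f(\bar x)}/\overline W$, with $(\bar E,\bar p)$ in place of $(E,p)$. The value of this function at $-i\infty$ is $1/\overline W$. So $|W|\ge c$.
\end{proof}

\subsection{Proof of Theorem \ref{th:unif}}

\subsubsection{Regular pairs}
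Let $(E,x)$ be $\kappa$-regular and $j\ge0$. By Lemma \ref{le:sin},
\begin{equation*}
|D_{n+1}(e(x_{j+1}))|\ge\kappa^2/\omega_{n+j},\qquad |\Pi_j(x)|\ge\kappa^2/\omega_j .
\end{equation*}
So \eqref{fact} and Proposition \ref{pro} give
\begin{equation}\label{R:sharp}
|R_j(E,x)|\le\kappa^{-4}\omega_j\lambda^j .
\end{equation}
This proves \eqref{R:dec}.

Let $(E',x')$ be another $\kappa$-regular pair, and put $\varrho=|E-E'|^{1/2}+|x-x'|$. Consider the $n$-th term of \eqref{fact} at $x_1$ or $x_2$. When we pass to the second pair, its numerator and denominator change by at most $\omega_n\varrho$. This follows from \eqref{ab:hol} and the Cauchy estimates. So the term changes by at most
\begin{equation*}
\kappa^{-4}\omega_n\min\{\varrho,e^{-\xi n}\}\le\kappa^{-4}\omega_ne^{-\xi n/2}\varrho^{1/2}.
\end{equation*}
Summing over $n$, we get \eqref{R:hol} for $R_0$ and $R_1$. For the other indices it follows from the difference equation. The same argument shows that $|W(E)-W(E')|\le C|E-E'|^{1/4}$.

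\subsubsection{Nonresonant energies}
Let $E$ be $\kappa$-nonresonant. We now normalize $u$ by $\|u\|=1$, and again write $U^\pm_n=a_\pm u_{\pm n}$. Since $|v'(p)|=2\pi|s(2p)|\ge2\pi\kappa$, formula \eqref{norm} and Proposition \ref{pro} give
\begin{equation}\label{aa}
|a_+a_-|\ge c\kappa .
\end{equation}
Only the terms with $n\ge j$ in \eqref{fact} have poles at $\pm p-jh$. By Lemma \ref{le:sin}, their residues there are at most $\kappa^{-1}\omega_ne^{-\xi n}$. So $|r_j^\pm|\le\kappa^{-1}\omega_je^{-\xi j}$. By \eqref{res}, $|U^\pm_{-j}|\le\kappa^{-1}\omega_je^{-\xi j}\lambda^{-j}$ for $j\ge1$. Combining this with \eqref{R:sharp}, we obtain
\begin{equation*}
|a_+a_-|\,|u_n|^2=|U_n^+U^-_{-n}|\le C\kappa^{-8}e^{-\xi|n|/2},\qquad n\in\Z .
\end{equation*}
By \eqref{aa}, $|u_n|^2\le C\kappa^{-9}e^{-\xi|n|/2}$.

Hence at least half of the mass of $u$ lies in $|n|\le C\ln(2/\kappa)$. The difference equation then gives $|u_0|+|u_{\pm1}|\ge c\kappa^C$. By \eqref{R:sharp}, it follows that $|a_\pm|\le C\kappa^{-C}$. By \eqref{aa}, $|a_\pm|\ge c\kappa^C$. This proves \eqref{U} and, since $\nu=|W|/|a_-|^2$, the first part of \eqref{nu}.

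Finally, let $E'$ be $\kappa$-nonresonant too. For any $M\ge1$, estimates \eqref{R:hol} and \eqref{U} give
\begin{equation*}
\|U^-(E)-U^-(E')\|\le C\kappa^{-C}\big(C^M|E-E'|^{1/8}+e^{-cM}\big).
\end{equation*}
We take $M$ to be a small multiple of $\ln(2+|E-E'|^{-1})$. Together with the estimates for $W$, this gives the second part of \eqref{nu}. \qed

\section{Products of sines}\label{s:sin}

The following estimates are standard. We include the proof for completeness.

\begin{lemma}\label{le:sin}
Let $z\in\C$, and let $J$ be a set of $n$ consecutive integers. Let $j_0\in J$ minimize $\|\re z+jh\|$. Then, uniformly in $z$ and $J$,
\begin{equation*}
\prod_{j\in J\setminus\{j_0\}}|s(z+jh)|\ge e^{-o(n)},\qquad
\prod_{j\in J}|s(z+jh)|\le e^{\pi n|\im z|+o(n)} .
\end{equation*}
\end{lemma}

\begin{proof}
For Diophantine $h$, the points $\re z+jh$, $j\in J$, have discrepancy $O(n^{-c})$ \cite[Chapter 2]{KN}. Consider the function
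\begin{equation*}
\ell(t)=\max\{\ln|s(t+i\im z)|,\ -C\ln n\},\qquad t\in\R/\Z .
\end{equation*}
Its variation is $O(\ln n)$, and its mean is $\pi|\im z|+O(1/n)$. By Koksma's inequality,
\begin{equation*}
\sum_{j\in J}\ell(\re z+jh)=\pi n|\im z|+O(n^{1-c}\ln n).
\end{equation*}
This gives the upper bound.

For the lower bound we can assume that $z$ is real, since $|s(z)|\ge|s(\re z)|$. For $j\ne j_0$ one has $\|z+jh\|\ge\gamma n^{-\tau}/2$. So, for large $C$, the truncation does not affect these terms. The omitted term is at most $\ln2$, and the lower bound follows.
\end{proof}

\end{document}
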